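\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[centering]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\hdim}{\dim_H}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cC}{\mathcal C}
\newcommand{\ho}{\widehat\omega}
\newcommand{\ve}{\varepsilon}

\begin{document}
\title{The spectrum of uniform Diophantine exponents on manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $n\ge2$, and let $\ho_0,\dots,\ho_{n-1}$ be the uniform exponents of approximation to a point of $\R^n$ by rational subspaces. We introduce a weak Liouville-type condition on the rational hyperplane sections of a curve. Under this condition, the joint spectrum of the $n$ exponents on the curve coincides, near the Dirichlet values, with their joint spectrum in $\R^n$, and each of these values is taken on a set of positive Hausdorff dimension. We deduce that the local spectrum of $\R^n$ is inherited by:
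\begin{enumerate}
\item every smooth non-degenerate manifold of dimension at least two;
\item every non-degenerate real algebraic curve defined over a number field, of any degree and genus;
\item almost every translate of any regular $C^2$ curve.
\end{enumerate}
\end{abstract}
\maketitle

\section{Introduction}
Let $n\ge2$ and $\theta\in\R^n$. For $0\le j\le n-1$, the \emph{uniform exponent} $\ho_j(\theta)$ is the supremum of the numbers $\omega$ such that, for every large $X$, some rational affine subspace $A$ of dimension $j$ satisfies
\[H(A)\le X\quad\text{and}\quad H(A)\dist(\theta,A)\le X^{-\omega}.\]
Here $H(A)$ is the height of $A$; see \cite{Lau,Mar}. Thus $\ho_0$ measures uniform simultaneous approximation, and $\ho_{n-1}$ measures the uniform smallness of one linear form. One always has $\ho_j\ge\frac{j+1}{n-j}$, and we call these lower bounds the \emph{Dirichlet values}. Write $\ho=(\ho_0,\dots,\ho_{n-1})$ and
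\[E(\theta):=\{\theta'\in\R^n:\ho(\theta')=\ho(\theta)\}.\]
If $\ho_{n-1}(\theta)<\infty$, then $\theta$ is \emph{totally irrational}: it lies on no rational hyperplane.

In the ambient space, the relation between the two extreme exponents is completely understood.

\medskip
\noindent\textbf{German--Marnat theorem} (\cite{Ger}, \cite[Theorem 3]{Mar}). \emph{A pair $(\lambda,w)$ of real numbers equals $(\ho_0(\theta),\ho_{n-1}(\theta))$ for some $\theta\in\R^n$ if and only if}
\begin{equation}\label{eq:German}
w\ge n\quad\text{and}\quad\frac{w-1}{(n-1)w}\le\lambda\le\frac{w-n+1}{w}.
\end{equation}

A smooth submanifold $\cM\subset\R^n$ is \emph{non-degenerate} at a point if the partial derivatives of all positive orders of a local parametrization span $\R^n$ there. By Kleinbock and Margulis \cite{KM}, almost every point of a non-degenerate manifold has the Dirichlet values. This says nothing about the following problem.

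\medskip
\noindent\textbf{Question.} \emph{Which values does $\ho$ take on a given manifold $\cM$?}
\medskip

For the exponents $\ho_0,\ho_{n-1}$ on the curve $(t,t^2,\dots,t^n)$, this is part of \cite[Problem 2.12]{Bug}. The whole spectrum of $\R^n$ need not occur, since Davenport and Schmidt \cite{DS} proved that $\ho_{n-1}\le2n-1$ at the totally irrational points of that curve.

The parabola has been studied most closely. Bugeaud and Laurent \cite{BL} found uncountably many values on it, and asked whether its spectrum has empty interior. Roy then proved the following.

\medskip
\noindent\textbf{Theorem R} (\cite{Roy07}). \emph{The values of $\ho_1(t,t^2)$ at transcendental $t$ form a dense subset of $[2,\frac{3+\sqrt5}2]$.}
\medskip

Roy \cite{Roy13} also determined the largest value on rational conics, and Moshchevitin \cite{Mos} has recently constructed totally irrational singular points on the graphs of rational polynomials of degree at least three. On analytic manifolds of dimension at least two, Kleinbock, Moshchevitin and Weiss \cite{KMW} constructed totally irrational points with large uniform exponents. These results do not produce an arbitrary prescribed value.

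We answer the Question in a neighbourhood of the Dirichlet values, for all $n$ exponents at once and for broad classes of manifolds.

We use the symbols $\ll$, $\gg$ and $\asymp$ in their usual sense, and $\|\cdot\|$ is the Euclidean norm. Put $N=n+1$. By a \emph{curve} we mean a $C^2$ map $\varphi:I\to\R^n$ on a compact interval, with $\varphi'$ nowhere zero. A vector $F=(F_0,\dots,F_n)\in\R^N$ then defines a function
\[F(t):=F_0+F_1\varphi_1(t)+\dots+F_n\varphi_n(t).\]
Our hypothesis asks that a point where the curve meets a rational hyperplane should look like a typical point of that hyperplane, in just one range of heights.

\begin{definition}\label{d:window}
A set $\cP=(Q_0+M\Z^N)\cap\cC$ is \emph{admissible} if $Q_0\in\Z^N$, $M$ is a positive integer, and $\cC\subset\R^N\setminus\{0\}$ is an open cone containing a vector $R_0$ with $R_0(t_0)=R_0'(t_0)=0$ at some interior point $t_0$ of $I$.

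The curve has the \emph{window property} if there is an admissible $\cP$ such that, for every $\delta\in(0,1)$, the following holds with some $\Gamma=\Gamma(\delta)$. For every large $h$, every $Q\in\cP$ with $\|Q\|\le e^h$ and every zero $\alpha\in I$ of $Q$, there is $\tau_0\in[h/\delta,\Gamma h]$ such that
\begin{equation}\label{eq:window}
|U(\alpha)|\ge Y^{-(n-1)-\delta}
\end{equation}
whenever $U\in\Z^N\setminus\R Q$, $\|U\|\le Y$ and $e^{\tau_0/2}\le Y\le e^{2\tau_0}$.
\end{definition}

\begin{theorem}\label{t:main}
Let $\varphi$ be a curve with the window property. There are $\ve,s>0$, depending only on $n$ and the function $\Gamma$, such that
\[\hdim\{t\in I:\varphi(t)\in E(\theta)\}\ge s\]
for every $\theta\in\R^n$ with $\ho_{n-1}(\theta)\le n+\ve$.
\end{theorem}

\begin{remark}
The proof iterates one step. Near a rational hyperplane which is almost tangent to the curve, we find a short arc on which Dirichlet's theorem is improved by a power. After renormalization, this arc is quantitatively dense in an $n$-dimensional torus. For a limited range of heights, it can therefore imitate an unconstrained point of $\R^n$. We use this freedom twice: to reproduce the exponents of $\theta$, and to create the next almost tangent hyperplane.
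\end{remark}

\begin{corollary}\label{c:German}
A curve with the window property contains points with $\ho_0=\lambda$ and $\ho_{n-1}=w$ whenever \eqref{eq:German} holds and $w\le n+\ve$. In particular, the spectra of $\ho_0$ and $\ho_{n-1}$ on the curve contain $[\frac1n,\frac{1+\ve}{n+\ve}]$ and $[n,n+\ve]$ respectively.
\end{corollary}

The corollary is immediate from Theorem \ref{t:main} and the German--Marnat theorem. We now state the applications.

\begin{theorem}\label{t:manifold}
Let $\cM\subset\R^n$ be one of the following:
\begin{enumerate}[\upshape(1)]\item a $C^\infty$ submanifold of dimension at least two, non-degenerate at some point;
\item a smooth real arc of a geometrically irreducible algebraic curve which is defined over a real number field and lies in no hyperplane.
\end{enumerate}
Then there are $\ve,s>0$ such that
\[\hdim\big(\cM\cap E(\theta)\big)\ge\dim\cM-1+s\]
for every $\theta\in\R^n$ with $\ho_{n-1}(\theta)\le n+\ve$. Hence $\cM$ and $\R^n$ have the same joint spectrum in the region $\ho_{n-1}\le n+\ve$.
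\end{theorem}

\begin{theorem}\label{t:translate}
Let $\varphi$ be any curve. For Lebesgue almost every $a\in\R^n$, the conclusion of Theorem \ref{t:main} holds for $\varphi+a$, with $\ve$ and $s$ depending only on $n$.
\end{theorem}

\begin{remark}
Theorem \ref{t:manifold} (2) includes $(t,\dots,t^n)$, and so applies to the classical exponents $\widehat\lambda_n$ and $\widehat w_n$. For that curve, \eqref{eq:window} follows from Liouville's inequality. For curves of degree greater than $n$, Liouville's inequality has the wrong exponent, and we use the quantitative Subspace Theorem. This gives no control of the position of the good range of heights, which is why $\tau_0$ may vary in Definition \ref{d:window}.
\end{remark}

\begin{remark}
The number $\ve$ is small, and we do not determine the spectrum beyond $n+\ve$. We also do not know whether the null set in Theorem \ref{t:translate} can be removed when $\varphi$ is non-degenerate.
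\end{remark}

\subsection*{Organization of the paper}
Section \ref{s:pgn} prepares the tools from the parametric geometry of numbers. Sections \ref{s:tangent} and \ref{s:cantor} prove Theorem \ref{t:main}. Section \ref{s:examples} verifies the window property in the three situations above.

\section{Successive minima and paths}\label{s:pgn}
For a linear form $f$ on $\R^N$ with $\|f\|\asymp1$, and for $q\ge0$, put
\[\|F\|_{f,q}:=\max\{\|F\|,e^q|f(F)|\}.\]
Let $L(f,q)=(L_1(f,q),\dots,L_N(f,q))$ consist of the logarithms of the successive minima of $\Z^N$ for this norm. By Minkowski's second theorem, they have sum $q+O(1)$. Write $S_k(x)$ for the sum of the $k$ smallest coordinates of $x\in\R^N$. For $f(F)=F\cdot(1,\theta)$, one has \cite[Proposition 3.1]{Roy16}
\begin{equation}\label{eq:dictionary}
\limsup_{q\to\infty}\frac{S_k(L(f,q))}q=\frac1{1+\ho_{n-k}(\theta)}\qquad(1\le k\le n).
\end{equation}

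We shall use three elementary facts.
\begin{enumerate}[(F1)]
\item If $\|f-ug\|\ll e^{-q_*}$ with $|u|\asymp1$, then $L(f,q)=L(g,q)+O(1)$ for $q\le q_*$.
\item Let $B_1,\dots,B_N$ be a basis of $\Z^N$ with $\|B_j\|_{f,q}\ll e^{x_j}$ and $\sum x_j=q+O(1)$. Then $L(f,q)$ is within $O(1)$ of the increasing rearrangement $x^*$ of $x$. Moreover, $F=\sum c_jB_j$ implies $|c_j|\ll e^{-x_j}\|F\|_{f,q}$.
\item Suppose that $\|B_j\|\ll e^{x_j}$ for $j\le n$ and $\|B_1\wedge\dots\wedge B_n\|\gg e^{x_1+\dots+x_n}$. Let $g$ be a unit form vanishing on these vectors. If $|f(B_j)|\ll e^{x_j-q}$ for $j\le n$ and $q$ is large, then $f=ug+O(e^{-q})$ with $|u|\asymp1$.
\end{enumerate}
In (F1) the two norms are comparable. The other two facts follow from Minkowski's theorem and Cramer's rule, applied in (F3) inside $\ker g$.

\begin{definition}
A \emph{path} is a continuous map $q\mapsto x(q)\in\R^N$ with $\sum_jx_j(q)=q$, together with a marked index. The marked coordinate has slope $1$ and the others are constant. The mark moves finitely often on bounded intervals, and it may pass from $r$ to $r'$ only when $x_{r'}\le x_r$.
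\end{definition}

Paths are unordered versions of the systems of Schmidt and Summerer \cite{SS} and Roy \cite{Roy15}.

\begin{theorem}[{\cite[Theorem 4.2]{Roy16}}]\label{t:Roy}
For each non-zero form $f$ there is a path $x$ on some $[q_0,\infty)$, with $0\le x_1\le\dots\le x_N$, such that $L(f,q)-x(q)$ is bounded.
\end{theorem}

We need a finite version of Roy's converse construction \cite{Roy15} which starts from a given basis. Say that a basis $(B_j)$ of $\Z^N$ \emph{fits} a position $x$ with mark $r$ if
\[\|B_j\|\ll e^{x_j}\ \text{ for all }j,\qquad \Big\|\bigwedge_{j\ne r}B_j\Big\|\gg\exp\Big(\sum_{j\ne r}x_j\Big).\]
Its \emph{form} is a unit form vanishing on all $B_j$ with $j\ne r$.

\begin{lemma}\label{l:realize}
Let $x$ be a path on $[q_1,q_2]$ with $q_1$ large. Suppose that a basis with form $g_0$ fits its initial position. Then some basis fits its final position and has a form $g$ satisfying
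\[\|g-g_0\|\ll e^{-q_1},\qquad L(g,q)=x(q)^*+O(1)\quad(q_1\le q\le q_2).\]
The constants depend only on $n$, the initial constants and the number of moves of the mark.
\end{lemma}
\begin{proof}
Suppose that $(B_j)$ fits $x(q)$ with mark $r$ and has form $g$. Since the basis is unimodular, $|g(B_r)|=\|\bigwedge_{j\ne r}B_j\|^{-1}\asymp e^{x_r-q}$. So (F2) gives $L(g,q)=x(q)^*+O(1)$. The basis continues to fit while $x_r$ increases.

When the mark passes to $r'$ at time $q$, replace $B_r$ by $B_r\pm kB_{r'}$ with $k=\lceil e^{x_r-x_{r'}}\rceil$. The new vector has norm $\ll e^{x_r}$. The product $\bigwedge_{j\ne r'}B_j$ changes by $\pm k\bigwedge_{j\ne r}B_j$. For one of the two signs, its norm is therefore at least $k\|\bigwedge_{j\ne r}B_j\|\gg\exp(\sum_{j\ne r'}x_j)$. Hence the new basis fits. By (F3), its form can be chosen within $O(e^{-q})$ of the old one, and (F1) shows that the earlier minima change by $O(1)$.
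\end{proof}

Next we extract, from the behaviour of $\theta$, short pieces which record its exponents. Fix $\eta\in(0,1)$ and put $\ve=\eta/(2n^2)$. Let $\ho_{n-1}(\theta)\le n+\ve$, and denote the number in \eqref{eq:dictionary} by $\chi_k$. Since $S_k\ge kS_1$,
\[\chi_k\ge\frac k{N+\ve}\ge\frac kN-\frac\eta{2nN^2}.\]
Call a vector $x\in\R^N$ with sum $q>0$ \emph{deep} if $\min_j x_j\le q/(N+\eta)$. From $S_k\le S_1+(k-1)(q-S_1)/n$ we obtain a number $\kappa_0>0$ such that
\begin{equation}\label{eq:deep}
x\text{ is deep}\quad\Longrightarrow\quad\frac{S_k(x)}q\le\frac kN-\frac\eta{nN(N+\eta)}\le\chi_k-\kappa_0\quad(1\le k\le n).
\end{equation}

\begin{lemma}\label{l:piece}
Let $1\le k\le n$ and $0<\kappa<\kappa_0$. There is a path with $1\le x_1\le\dots\le x_N\le1+\eta$ which starts with mark $1$, ends with mark $N$, and satisfies:
\begin{enumerate}[\upshape(1)]
\item $S_j(x(q))\le(\chi_j+\kappa)q$ for all $j\le n$ and all $q$;
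\item $S_k(x(q))\ge(\chi_k-\kappa)q$ for some $q$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take the path of Theorem \ref{t:Roy} for $\theta$. Its first coordinate is unbounded because $\chi_1>0$. Choose a large $q_*$ at which (2) holds, such that (1) holds for $q\ge q_*/2$. By \eqref{eq:deep}, $x(q_*)$ is not deep. Hence
\[x_N(q_*)\le q_*-nx_1(q_*)<(1+\eta)x_1(q_*).\]
Let $q_-$ be the first time at which $x_1$ equals $x_1(q_*)$, and $q_+$ the last time at which $x_N$ equals $x_N(q_*)$. The mark is $1$ just before $q_-$ and $N$ just after $q_+$. Also $q_-\ge Nx_1(q_*)\ge q_*/2$. Restrict the path to $[q_-,q_+]$, keeping the moves of the mark at both ends, and rescale by $1/x_1(q_*)$.
\end{proof}

\section{Proof of Theorem \ref{t:main}: almost tangent hyperplanes}\label{s:tangent}
Let $\varphi$ have the window property. Put
\[\nu=\frac1{4n},\qquad\rho=\frac\nu{100N},\qquad\sigma=\frac\rho2.\]
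Choose $\delta>0$ small in terms of $n$, as specified below, and set
\[\Gamma=\Gamma(\delta),\qquad\eta=\frac\sigma{4n\Gamma},\qquad\ve=\frac\eta{2n^2}.\]
Write $f_t(F)=F(t)$ and $D_t(F)=F'(t)$. These two forms are uniformly independent. So there are vectors $E_t$ with $\|E_t\|\ll1$, $E_t(t)=0$ and $E_t'(t)=1$.

For the same reason, we may fix an open interval $I_0\ni t_0$ with closure in the interior of $I$, and a compact set $\cC_0\subset\cC$, with the following property. If $t\in I_0$ and $g$ is close enough to $\pm f_t/\|f_t\|$, then $\ker g\cap\ker D_t$ contains a unit vector of $\cC_0$.

\begin{definition}
A triple $(Q,\alpha,h)$ is \emph{flat} if $Q\in\cP$, $\|Q\|\le e^h$, $Q(\alpha)=0$,
\[e^{-h}\le|Q'(\alpha)|/\|Q\|\le e^{-\sigma h},\]
and its \emph{interval} $[\alpha-e^{-2Nh},\alpha+e^{-2Nh}]$ lies in $I_0$.
\end{definition}

Fix a flat triple with $h$ large. Let $P$ be a primitive integer vector proportional to $Q$, and put $H=\|P\|$ and $\psi=|P'(\alpha)|/H$. Take $\tau_0$ from Definition \ref{d:window} and let $\Delta=\delta\tau_0$, so that $\Delta\ge h$. Then
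\begin{equation}\label{eq:Liou}
|U(\alpha)|\ge e^{-2\Delta}\max\{\|U\|,e^{\tau_0/2}\}^{1-n}\qquad(U\in\Z^N\setminus\Z P,\ \|U\|\le e^{2\tau_0}).
\end{equation}
The constant in each term $O(\Delta)$ below depends only on $n$. We take $\delta$ so small that all these terms are less than $\rho\tau_0/10$ in absolute value. Other implied constants may depend on the curve and on $\cP$, but not on the triple.

We shall locate zeros by Taylor's formula. If $t$ stays away from the ends of $I$ and $|F(t)|\,\|F\|=o(F'(t)^2)$, then $F$ has a zero $t'$ with
\begin{equation}\label{eq:Newton}
|t'-t|\asymp|F(t)/F'(t)|,\qquad|F'(t')|\asymp|F'(t)|.
\end{equation}

\subsection{A power saving}
Part (3) of the next lemma is where the tangency is used.

\begin{lemma}\label{l:gain}
There are $\tau=\tau_0+O(\Delta)$, a point $\beta$, a basis $U_1,\dots,U_n,P$ of $\Z^N$, and numbers $x_1\le\dots\le x_n$ such that:
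\begin{enumerate}[\upshape(1)]
\item $|P(\beta)|=e^{-n\tau}$, $|\beta-\alpha|=e^{-n\tau+O(\Delta)}$ and $|U_j(\beta)|\le e^{-n\tau}$;
\item $\|U_j\|\ll e^{x_j}$, $x_j=\tau+O(\Delta)$, $\sum x_j=n\tau+O(1)$ and $\|U_1\wedge\dots\wedge U_n\|\gg e^{n\tau}$;
\item $x_1\le\tau-\sigma h/n^2+O(1)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Put $Y=e^{\tau_0}$, and let $\pi$ be the orthogonal projection onto $P^\perp$. It preserves values at $\alpha$. The lattice $\pi\Z^N$ has covolume $1/H$, and the norm
\[|G|_*:=\max\{\|G\|/Y,\ HY^{n-1}|G(\alpha)|\}\]
on $P^\perp$ has a unit ball of volume $\asymp1/H$. So its successive minima satisfy $\lambda_1\cdots\lambda_n\asymp1$. Choose a basis $G_1,\dots,G_n$ of the lattice with $|G_i|_*\asymp\lambda_i$.

A lift of $G_1$ to $\Z^N$ has norm $\ll\lambda_1Y+H$, and its value at $\alpha$ is $\ll\lambda_1Y^{1-n}$. By \eqref{eq:Liou}, $\lambda_1\ge e^{-O(\Delta)}$. Hence $\lambda_i=e^{O(\Delta)}$ for every $i$.

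The vector $G=Y\pi E_\alpha$ satisfies $|G|_*\ll1$ and $G'(\alpha)=Y(1+O(\psi))$. Its $i$-th coordinate in our basis is $\ll1/\lambda_i$, by Cramer's rule. So there is an index $l$ with $|G_l'(\alpha)|\gg\lambda_lY$.

For $i\in\{1,l\}$, choose a lift $U=G_i+uP\in\Z^N$ such that $|u|\asymp\lambda_iY/H$ and $uP'(\alpha)G_i'(\alpha)\ge0$. Then
\[\|U\|\asymp\lambda_iY,\qquad|U(\alpha)|\ll\frac{\lambda_i}{HY^{n-1}},\qquad|U'(\alpha)|\gg|G_i'(\alpha)|+\psi\lambda_iY.\]
By \eqref{eq:Newton} and \eqref{eq:Liou}, $U$ has a zero $\beta$ with $|\beta-\alpha|\asymp|U(\alpha)/U'(\alpha)|=Y^{-n}e^{O(\Delta)}$. Since $|P(\beta)|\asymp\psi H|\beta-\alpha|$, we get
\[\|U\|^n|P(\beta)|\ll\lambda_i^n\,\frac{\psi\lambda_iY}{|U'(\alpha)|}.\]
For $i=1$ this is $\ll\lambda_1^n$. For $i=l$ it is $\ll\psi\lambda_l^n\ll\psi\lambda_1^{-n(n-1)}$. The better of the two choices gives
\begin{equation}\label{eq:gain}
\|U\|^n|P(\beta)|\ll\psi^{1/n}\le e^{-\sigma h/n}.
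\end{equation}
Fix that choice, and define $\tau$ by $|P(\beta)|=e^{-n\tau}$.

Now project $\Z^N$ along $P$ onto $\ker f_\beta$. The image is a lattice of covolume $\asymp e^{n\tau}$ which contains $U$. Let $\widetilde U_1,\dots,\widetilde U_n$ be a reduced basis of it, with norms $e^{x_1}\le\dots\le e^{x_n}$. Then $\sum x_j=n\tau+O(1)$, and \eqref{eq:gain} gives (3). Choose lifts $U_j=\widetilde U_j+u_jP\in\Z^N$ with $|u_j|\le1$. This gives (1), and also
\begin{equation}\label{eq:Ualpha}
|U_j(\alpha)|\le e^{-n\tau+O(\Delta)}\|U_j\|.
\end{equation}
Comparing this with \eqref{eq:Liou} yields $\|U_1\|\ge e^{\tau-O(\Delta)}$. As $\|U_j-\widetilde U_j\|\le e^h$, we obtain $x_1\ge\tau-O(\Delta)$, and all of (2) follows.
\end{proof}

Put
\[q_1=x_1+\sum_{j=1}^nx_j=n\tau+x_1+O(1),\qquad q_3=q_1+\nu\tau.\]
Since $h\ge\tau/(2\Gamma)$, Lemma \ref{l:gain} (3) gives $x_1\le(1-\frac\sigma{3n^2\Gamma})\tau$. Hence
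\begin{equation}\label{eq:x1deep}
x_1\le q_1/(N+\eta).
\end{equation}

\subsection{Imitating an arbitrary linear form}
\begin{lemma}\label{l:imitate}
Let $f$ be any linear form with $f=vf_\beta+O(e^{-q_1})$, where $|v|\asymp1$. There are at least $e^{\tau/7}$ points $\xi$, at mutual distances at least $3e^{-N\tau}$, with the following properties. We have $\xi-\alpha=(1+o(1))(\beta-\alpha)$. Moreover, there are $\gamma\in\mathrm{SL}_N(\Z)$, congruent to the identity modulo $M$, and a real $w$ with $|w|\asymp1$, such that for all $F\in\R^N$,
\begin{align}
\|\gamma F-F\|&\ll e^{-\tau/5}\|F\|_{f,q_1},\label{eq:im1}\\
|w\,(\gamma F)(\xi)-f(F)|&\ll e^{-q_3}\|F\|_{f,q_1}.\label{eq:im2}
\end{align}
Consequently $L(f_\xi,q)=L(f,q)+O(1)$ for $q_1\le q\le q_3$.
\end{lemma}
\begin{proof}
Write $\xi=\alpha+1/u$ and $u_0=1/(\beta-\alpha)$, and let $u$ range over $[u_0,u_0+e^{(n-1/3)\tau}]$. Then $u/u_0=1+o(1)$ and $|P(\xi)|\asymp e^{-n\tau}$. Put $\omega_j=U_j(\alpha)/P'(\alpha)$. By \eqref{eq:Ualpha}, $|\omega_j|\le e^{-(n-1)\tau+O(\Delta)}$. Taylor's formula gives
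\[uP(\xi)=P'(\alpha)\big(1+O(|\psi u|^{-1})\big),\qquad uU_j(\xi)=uU_j(\alpha)+U_j'(\alpha)+O(\|U_j\|/|u|).\]
Dividing, we find
\begin{equation}\label{eq:line}
\frac{U_j(\xi)}{P(\xi)}=u\omega_j+\frac{U_j'(\alpha)}{P'(\alpha)}+O(e^{-\tau/2}).
\end{equation}

Let $T=e^{(n-1/2)\tau}$. If $a\in\Z^n\setminus\{0\}$ and $\|a\|\ll e^{\nu\tau}$, then \eqref{eq:Liou} applied to $\sum a_jU_j$ shows that
\[T|a\cdot\omega|\ge e^{(1/2-(n-1)\nu)\tau-O(\Delta)}\ge e^{\tau/5}.\]
Therefore the minimum of $T|a\cdot\omega|+e^{-\nu\tau}\|a\|$ over all non-zero $a\in\Z^n$ tends to infinity with $h$. This expression is twice the support function of the convex body
\[K=\{u\omega+z:|u|\le T/2,\ \|z\|\le e^{-\nu\tau}/2\}.\]
By Mahler's transference theorem \cite{Cas}, the covering radius of a symmetric convex body, multiplied by the first minimum of its polar body, is $O_n(1)$. Hence $K+M\Z^n=\R^n$.

It follows from \eqref{eq:line} that each subinterval of length $T$ in the range of $u$ contains a point for which
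\begin{equation}\label{eq:target}
\frac{U_j(\xi)}{P(\xi)}+k_j=\frac{f(U_j)}{f(P)}+O(e^{-\nu\tau})\qquad(1\le j\le n)
\end{equation}
with $k_j\in M\Z$. Here $|f(P)|\asymp e^{-n\tau}$ and $|f(U_j)|\ll e^{x_j-q_1}$, by the assumption on $f$. Comparing \eqref{eq:line} at $u$ and at $u_0$ gives $|k_j|\le e^{2\tau/3+O(\Delta)}$. Using every second subinterval, we obtain at least $e^{\tau/7}$ points $\xi$. Their mutual distances are $\gg T/u_0^2$, and so exceed $3e^{-N\tau}$.

Define $\gamma P=P$, $\gamma U_j=U_j+k_jP$ and $w=f(P)/P(\xi)$. If $F=c_0P+\sum c_jU_j$, then (F2) gives $|c_j|\ll e^{-x_1}\|F\|_{f,q_1}$. Now $\gamma F-F=(\sum c_jk_j)P$ proves \eqref{eq:im1}, and \eqref{eq:target} proves \eqref{eq:im2}.

For $q_1\le q\le q_3$ these estimates give $\|\gamma F\|_{f_\xi,q}\ll\|F\|_{f,q}$. Thus $L_j(f_\xi,q)\le L_j(f,q)+O(1)$ for each $j$. Both sides have sum $q+O(1)$, so equality holds up to $O(1)$.
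\end{proof}

\section{Proof of Theorem \ref{t:main}: the Cantor construction}\label{s:cantor}
Fix $\theta$ with $\ho_{n-1}(\theta)\le n+\ve$, and keep the notation $\chi_j$ and $\kappa_0$ of Section \ref{s:pgn}.

\begin{proposition}\label{p:step}
Let $1\le k\le n$ and $0<\kappa<\kappa_0$. Let $(Q,\alpha,h)$ be flat, with $h$ large in terms of $k$ and $\kappa$. Then there are $h^+\in[2h,2\Gamma h]$ and at least $e^{h^+/8}$ flat triples $(Q^+,\alpha^+,h^+)$ with the following properties.
\begin{enumerate}[\upshape(1)]
\item Their intervals lie in the interval of $(Q,\alpha,h)$, at mutual distances at least $e^{-Nh^+}$.
\item Every point $\zeta$ of these intervals satisfies
\[S_j(L(f_\zeta,q))\le(\chi_j+2\kappa)q\qquad\big(j\le n,\ (N+\eta)h\le q\le(N+\eta)h^+\big),\]
and $S_k(L(f_\zeta,q))\ge(\chi_k-2\kappa)q$ for some $q$ in this range.
\end{enumerate}
\end{proposition}
\begin{proof}
We use the notation of Section \ref{s:tangent}. Implied constants, other than those in $O(\Delta)$, may now depend on the path supplied by Lemma \ref{l:piece}. Put
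\[b=(1+4\rho)\tau,\qquad h^+=(1+6\rho)\tau.\]
Then $2h\le h^+\le2\Gamma h$, $\ h^+/8\le\tau/7$ and $(N+\eta)h^+\le(N+\nu/2)\tau$.

\medskip
\noindent\textbf{Step 1: a model path.} Scale the path of Lemma \ref{l:piece} by $(1+\rho)\tau$, and let $y$ be its initial position. All its coordinates lie in $[(1+\rho)\tau,(1+3\rho)\tau]$, so they exceed $x_1,\dots,x_n$.

Start at time $q_1$ from $(x_1,\dots,x_n,x_1)$ with mark $N$. The basis $U_1,\dots,U_n,P$ fits this position. Raise the coordinates with indices $N,n,\dots,1$, in this order, to $y_N,y_n,\dots,y_1$. Then follow the scaled path. Finally, raise the last coordinate to $b$. This defines a path $z$ on an interval $[q_1,q_2]$, where $q_2\le Nb$.

Along the whole of $z$ we have $S_j(z(q))\le(\chi_j+\kappa)q$ for $j\le n$. Indeed, until the first coordinate moves, $z(q)$ is deep by \eqref{eq:x1deep}. While the first coordinate rises to $y_1$, each $S_j(z(q))/q$ increases to its value at $y$. On the scaled path the bound is Lemma \ref{l:piece} (1), and on the last segment each $S_j$ is constant. At the end,
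\begin{equation}\label{eq:enddeep}
\frac{q_2}{z_1(q_2)}\ge n+\frac{1+4\rho}{1+3\rho}\ge N+\eta.
\end{equation}
Let $B_1,\dots,B_N$ and $g$ be the final basis and form given by Lemma \ref{l:realize}. Thus $\|B_j\|\ll e^b$, $g(B_j)=0$ for $j\le n$, and $|g(B_N)|\ll e^{b-q_2}$. By (F3) and Lemma \ref{l:gain}, $g=vf_\beta+O(e^{-q_1})$ with $|v|\asymp1$.

\medskip
\noindent\textbf{Step 2: the next almost tangent hyperplane.} Choose $R_1\in\ker g\cap\ker D_\beta$ of norm $e^{b+\rho\tau}$, with direction in $\cC_0$. The space $\ker g$ has dimension $n\ge2$, and $D_\beta$ has norm $\asymp1$ on it. So for any fixed $A$, a comparison of volumes gives $R\in\ker g$ with
\[\|R-R_1\|\ll_Ae^b,\qquad|R'(\beta)|\ge Ae^b,\qquad\dist(R,\R B_1)\ge Ae^b.\]
Round the coordinates of $R$ in the basis $(B_j)$ to obtain $F\in Q_0+M\Z^N$. Rounding into a residue class in this way goes back to \cite{DS}. If $A$ is large enough, then
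\[\|F-R_1\|\ll e^b,\quad|F'(\beta)|\asymp e^b,\quad\dist(F,\R B_1)\gg e^b,\quad|g(F)|\ll e^{b-q_2}.\]
The last two estimates provide a form $f$ with
\[f(B_1)=f(F)=0,\qquad\|f-g\|\ll e^{-q_2}.\]
By (F1) and \eqref{eq:enddeep},
\begin{equation}\label{eq:fprofile}
\begin{aligned}
L(f,q)&=z(q)^*+O(1)&&(q_1\le q\le q_2),\\
L_1(f,q)&\le q/(N+\eta)+O(1)&&(q\ge q_2).
\end{aligned}
\end{equation}

\medskip
\noindent\textbf{Step 3: returning to the curve.} Apply Lemma \ref{l:imitate} to $f$. For each resulting pair $\xi,\gamma$, put $Q^+=\gamma F$. Since $\|F\|_{f,q_1}=\|F\|\asymp e^{b+\rho\tau}$, estimates \eqref{eq:im1} and \eqref{eq:im2} give
\[\|Q^+-F\|=o(e^b),\qquad|Q^+(\xi)|\ll e^{b+\rho\tau-q_3},\qquad|(Q^+)'(\xi)|\asymp e^b.\]
In particular $Q^+\in\cP$. By \eqref{eq:Newton}, it has a zero $\alpha^+$ with
\[|\alpha^+-\xi|\ll e^{\rho\tau-q_3},\qquad|(Q^+)'(\alpha^+)|/\|Q^+\|\asymp e^{-\rho\tau}.\]
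As $q_3=(N+\nu)\tau+O(\Delta)$, every $\zeta$ within $e^{-2Nh^+}$ of $\alpha^+$ satisfies
\begin{equation}\label{eq:zeta}
|\zeta-\xi|\ll e^{-(N+\nu/2)\tau}.
\end{equation}
Also $|\xi-\alpha|=o(e^{-2Nh})$. Hence the triples $(Q^+,\alpha^+,h^+)$ are flat and satisfy (1).

To prove (2), we distinguish two ranges of $q$.

\noindent\textbf{Case 1}: $(N+\eta)h\le q\le q_1$. We have $|P(\zeta)|\asymp e^{-n\tau}$. So \eqref{eq:x1deep} gives
\[L_1(f_\zeta,q)\le\max\{h,q-n\tau\}+O(1)\le\frac q{N+\eta}+O(1),\]
and \eqref{eq:deep} gives the upper bounds.

\noindent\textbf{Case 2}: $q_1\le q\le(N+\eta)h^+$. By \eqref{eq:zeta}, (F1) and Lemma \ref{l:imitate}, we have $L(f_\zeta,q)=L(f,q)+O(1)$. The upper bounds follow from \eqref{eq:fprofile}, Step 1 and \eqref{eq:deep}. The lower bound follows from Lemma \ref{l:piece} (2).
\end{proof}

\begin{proof}[Completing the proof of Theorem \ref{t:main}]
Flat triples exist with arbitrarily large $h$. To see this, round $AR_0+A^{3/4}E_{t_0}$ to a vector $Q\in Q_0+M\Z^N$, where $A$ is large. Then $Q\in\cP$. By \eqref{eq:Newton}, it has a zero $\alpha=t_0+O(A^{-3/4})$ with $|Q'(\alpha)|/\|Q\|\asymp A^{-1/4}$. Take $h=\log\|Q\|$.

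Choose pairs $(k_i,\kappa_i)$, $i\ge0$, such that $\kappa_i\to0$ and each $k\le n$ occurs infinitely often. Start from a flat triple with a large parameter $h_0$. By repeating pairs as often as necessary, we may assume that Proposition \ref{p:step} applies to $(k_i,\kappa_i)$ whenever $h\ge2^ih_0$. Apply it with this pair to every triple of generation $i$.

The nested intervals define a Cantor set $\mathcal K$. For $\zeta\in\mathcal K$, the ranges in Proposition \ref{p:step} (2) cover all large $q$. Hence $\limsup S_k(L(f_\zeta,q))/q=\chi_k$ for every $k\le n$. By \eqref{eq:dictionary}, $\varphi(\zeta)\in E(\theta)$.

Define a probability measure $\mu$ on $\mathcal K$ by dividing the mass of each interval equally among its children. Let $h_0<h_1<\cdots$ be the parameters of the intervals containing $\zeta\in\mathcal K$, and let $e^{-Nh_{i+1}}\le r<e^{-Nh_i}$ with $i\ge1$. The ball $B(\zeta,r)$ meets only one interval of generation $i$. Therefore
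\[\mu(B(\zeta,r))\le e^{-h_i/8}\le e^{-h_{i+1}/(16\Gamma)}\le r^{1/(16N\Gamma)}.\]
The mass distribution principle \cite{Fal} gives the theorem with $s=1/(16N\Gamma)$.
\end{proof}

\section{Some examples}\label{s:examples}
\subsection{Non-degenerate manifolds and proof of Theorem \ref{t:manifold} (1)}
Let $\varphi$ be a smooth parametrization of $\cM$ near $0\in\R^d$, non-degenerate at $0$, where $d\ge2$. We regard each $F\in\R^N$ as the function $F\cdot(1,\varphi)$. Non-degeneracy says that no non-zero $F$ has zero Taylor series at $0$.

\begin{lemma}\label{l:section}
There is $R_0\in\R^N$ with $R_0(0)=0$ and $\nabla R_0(0)\ne0$ which has the following property. If the restriction of $F\in\R^N$ to the hypersurface $\{R_0=0\}$ has zero Taylor series at $0$, then $F\in\R R_0$.
\end{lemma}
\begin{proof}
Among the $R$ with $R(0)=0$ and $\nabla R(0)\ne0$, choose one for which the space $G$ of Taylor series of restrictions to $\{R=0\}$ has maximal dimension. Use coordinates $(y,r)$ with $r=R$, so that $G\subset\R[[y]]$. Let $G_0\subset G$ consist of the series without constant term. It is non-zero because $d\ge2$ and $\varphi$ is an immersion.

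Suppose that some $S\notin\R R$ restricts to zero. Its Taylor series is $r^j(g(y)+O(r))$, with $j\ge1$ and $g\ne0$. After subtracting a multiple of $R$, we may assume that $j\ge2$ or that $g$ is not constant.

Let $T\in\R^N$ vanish at $0$. For small $u$, the equation $R=uT$ defines a series $r=r_u(y)$, and $r_u/u\to T(y,0)$ coefficientwise as $u\to0$. Hence
\[F(y,r_u(y))\to F(y,0)\quad(F\in\R^N),\qquad u^{-j}S(y,r_u(y))\to g(y)T(y,0)^j.\]
Linear independence is an open condition. So the maximality of $\dim G$ forces $gT^j\in G_0$ for every $T\in G_0$. Differentiating in $T$, we see that multiplication by $gT^{j-1}$ preserves $G_0$. By the Cayley--Hamilton theorem, $gT^{j-1}$ is algebraic over $\R$, and hence constant. For $j=1$ we excluded this. For $j\ge2$ and $T\ne0$ it is impossible, since the series is non-zero and has no constant term.
\end{proof}

For a map $g$ from a ball $B$ to $\R^{n-1}$, let $\mathcal B(g,Z)$ be the set of $y\in B$ such that
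\[|W\cdot(1,g(y))|\le Z^{-(n-1)-\delta/2}\quad\text{for some }W\in\Z^n,\ 0<\|W\|\le Z.\]
Consider a compact family of smooth maps $g$, each non-degenerate at the centre of $B$. After shrinking $B$, for each $\delta>0$ there is $c>0$ such that
\begin{equation}\label{eq:KM}
\operatorname{Leb}\mathcal B(g,Z)\ll Z^{-c}\quad\text{uniformly in $g$ and $Z\ge1$}.
\end{equation}
This is the quantitative non-divergence estimate of \cite[Proposition 2.3 and Theorem 5.4]{KM}. Its hypotheses hold uniformly in the family by \cite[Proposition 3.4]{BKM}.

\begin{proof}[Proof of Theorem \ref{t:manifold} (1)]
Take $R_0$ from Lemma \ref{l:section}. After permuting the coordinates of $\R^n$, its last coordinate is non-zero. Choose local coordinates $(t,z,r)\in\R\times\R^{d-2}\times\R$ with $r=R_0$.

For $R$ in a narrow open cone $\cC$ around $R_0$, the zero set of $R$ in a small box lies on a graph $r=r_R(y)$, where $y=(t,z)\in B$. These graphs are uniformly Lipschitz. Let $g_R(y)$ consist of the first $n-1$ coordinates of $\varphi(y,r_R(y))$. By Lemma \ref{l:section}, $g_{R_0}$ is non-degenerate at $0$. So, after narrowing $\cC$ and shrinking the box, \eqref{eq:KM} holds for all $g_R$.

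Consider the curves $t\mapsto\varphi(t,z,r)$ for small $(z,r)$. The set $\cP=\Z^N\cap\cC$ is admissible for each of them, since a small perturbation of $R_0$ vanishes to second order at $t=0$.

Fix $\delta$, and let $A$ be large in terms of $n$, $\delta$ and $c$. Suppose that \eqref{eq:window} fails on such a curve for $Q$, $\alpha$, $U$ and some $Y\ge(2\|Q\|)^A$. The integer vector $W=Q_nU-U_nQ$ is non-zero and has last coordinate $0$. It satisfies
\[\|W\|\le2\|Q\|Y,\qquad|W(\alpha)|\le\|Q\|Y^{-(n-1)-\delta}.\]
Hence $(\alpha,z)\in\mathcal B(g_Q,Z)$ for a power of two $Z\in[2\|Q\|Y,4\|Q\|Y]$. So $(z,r)$ lies in the image of $\mathcal B(g_Q,Z)$ under the Lipschitz map $y\mapsto(z,r_Q(y))$, and this image has measure $\ll Z^{-c}$.

These measures are summable over $Q\in\cP$ and powers of two $Z\ge\|Q\|^A$. By the Borel--Cantelli lemma, almost every $(z,r)$ belongs to only finitely many of the images. The corresponding curves have the window property, with $\Gamma=\max\{4A,1/\delta\}$ and $\tau_0=\Gamma h$. It suffices here to treat countably many $\delta$.

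The function $\Gamma$ does not depend on $(z,r)$. So by Theorem \ref{t:main}, almost every one of these curves meets the Borel set $E(\theta)$ in dimension at least $s$. Marstrand's slicing inequality \cite[Chapter 7]{Fal} gives $\hdim(\cM\cap E(\theta))\ge d-1+s$.
\end{proof}

\subsection{Algebraic curves and proof of Theorem \ref{t:manifold} (2)}
We use Schmidt's quantitative Subspace Theorem.

\begin{theorem}[\cite{Sch}]\label{t:subspace}
Let $\ell_1,\dots,\ell_k$ be independent linear forms in $k\ge2$ variables, with coefficients in a number field of degree $D$, and let $0<\delta<1$. The solutions $y\in\Z^k$ of
\[|\ell_1(y)\cdots\ell_k(y)|<|\det(\ell_1,\dots,\ell_k)|\,\|y\|^{-\delta}\]
with $\|y\|>\max\{(k!)^{8/\delta},H(\ell_1),\dots,H(\ell_k)\}$ lie in $O_{k,D,\delta}(1)$ proper subspaces of $\Q^k$.
\end{theorem}

The next lemma is an interval result of the kind proved in much greater generality by Evertse and Ferretti \cite{EF}. We deduce the case we need from Theorem \ref{t:subspace}.

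\begin{lemma}\label{l:intervals}
Let $\ell$ be a real linear form which is injective on $\Z^n$. Suppose that its coefficients lie in a number field of degree at most $D$ and have logarithmic heights at most $h$, where $h\ge2n$. Let $0<\delta<1$. There is $A=A(n,D,\delta)$ such that, as $x$ runs over the non-zero integer solutions of
\[|\ell(x)|\le\|x\|^{-(n-1)-\delta},\]
the numbers $\log\|x\|$ are covered by $[0,Ah]$ and at most $A$ intervals of the form $[a,Aa]$.
\end{lemma}
\begin{proof}
We prove the statement for the solutions in a rational subspace $S$, by induction on $k=\dim S$. The case $k=0$ is empty. Let $e^v$ be the covolume of $S\cap\Z^n$, and let $A_0$ be large in terms of $n$, $D$ and $\delta$.

By Hadamard's inequality, the solutions with $\log\|x\|<v/k$ span a proper subspace of $S$. Those with $v/k\le\log\|x\|\le A_0(h+v)$ are covered by $[0,2A_0h]$ if $v\le h$, and by one interval of bounded ratio otherwise.

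Suppose that $\log\|x\|>A_0(h+v)$. Write $x=\sum y_ib_i$ in a reduced basis of $S\cap\Z^n$, so that $\|b_i\|\ll e^v$ and $\|y\|\ll\|x\|\ll e^v\|y\|$. The numbers $\ell(b_i)$ have logarithmic height $O(h+v)$, and Liouville's inequality gives $|\ell(b_1)|\ge e^{-O(h+v)}$. If $k=1$, there are no such solutions. If $k\ge2$, then
\[|\ell(x)y_2\cdots y_k|\ll\|x\|^{-\delta},\]
and the left side is less than $|\ell(b_1)|\,\|y\|^{-\delta/2}$. Theorem \ref{t:subspace} confines $x$ to boundedly many proper subspaces of $S$. The induction hypothesis applies to all the proper subspaces obtained.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:manifold} (2)]
Let $C$ be the projective curve, defined over the real number field $K$, and let $\varphi$ parametrize a compact part of the arc. A general hyperplane meets $C$ transversally, in points which span that hyperplane \cite[Lecture 18]{Har}. The incidence variety of points of $C$ and hyperplanes through them is geometrically irreducible. So, by Hilbert's irreducibility theorem, the points of the section are also conjugate over $K$, for all hyperplanes outside a thin set.

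The rational points of a thin set over $K$ form a thin set over $\Q$, and such a set misses a residue class modulo some prime $M$ \cite[\S\S3.2, 3.3 and 3.6]{Ser}. Let $\cP=Q_0+M\Z^N$, where $Q_0$ represents this class. If $Q\in\cP$ and $Q(\alpha)=0$, then any $U\in\Z^N$ vanishing at $\alpha$ vanishes on the whole section. Hence $U\in\R Q$.

Let $\|Q\|\le e^h$, and let $P$ be primitive and proportional to $Q$. The point $\varphi(\alpha)$ has bounded degree. It has logarithmic height $O(h)$, as one sees by specializing the Chow form of $C$ at $Q$. Complete $P$ to a basis of $\Z^N$ with entries of size $e^{O(h)}$. Evaluation at $\alpha$ then becomes an injective form $\ell$ on $\Z^N/\Z P\cong\Z^n$, whose coefficients have logarithmic height $O(h)$.

Suppose that \eqref{eq:window} fails for $U$ and $Y$, where $\log Y\ge A_1h$ and $A_1$ is large. The class $x$ of $U$ satisfies $\|x\|\le e^{O(h)}Y$, so $|\ell(x)|\le\|x\|^{-(n-1)-\delta/2}$. Liouville's inequality $|\ell(x)|\ge(e^h\|x\|)^{-O(1)}$ shows that $\log\|x\|\asymp\log Y$.

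By Lemma \ref{l:intervals}, the values $\log Y\ge A_1h$ at which \eqref{eq:window} fails therefore lie in boundedly many intervals of bounded ratio. Each of them meets boundedly many of the intervals $[4^jA_1h,4^{j+1}A_1h]$, $j\ge0$. So one of the latter, with $j$ bounded in terms of $C$ and $\delta$, contains no such value. Taking $A_1\ge1/\delta$ and $\tau_0=2\cdot4^jA_1h$ proves the window property, and Theorem \ref{t:main} applies.
\end{proof}

\subsection{Translates and proof of Theorem \ref{t:translate}}
Restrict $a$ to a ball, so that all the curves $\varphi+a$ lie in a fixed ball $B'\subset\R^n$. Take $\cP=\Z^N\setminus\{0\}$.

Suppose that the hyperplane of $Q\in\cP$ meets $B'$, and choose $i\ge1$ with $|Q_i|$ maximal. The hyperplane is the graph of a uniformly Lipschitz affine function of the other $n-1$ coordinates. Let $B_{Q,Z}$ be the part of this graph lying over $\mathcal B(\mathrm{id},Z)$, where $\mathrm{id}$ is the identity map of the projection of $B'$. Summing the measures of the slabs which define $\mathcal B(\mathrm{id},Z)$ shows that $B_{Q,Z}$ has $(n-1)$-dimensional measure $\ll Z^{-\delta/2}$.

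As in the proof of Theorem \ref{t:manifold} (1), a failure of \eqref{eq:window} for $\varphi+a$ with $Y\ge(2\|Q\|)^A$ puts $\varphi(\alpha)+a$ in $B_{Q,Z}$, for a power of two $Z\ge Y$. Thus $a\in B_{Q,Z}-\varphi(I)$. This set is a Lipschitz image of $B_{Q,Z}\times I$, so its Lebesgue measure is $\ll Z^{-\delta/2}$.

For $A$ large in terms of $n$ and $\delta$, these measures are summable over $Q$ and $Z$. By the Borel--Cantelli lemma, $\varphi+a$ has the window property for almost every $a$, with $\Gamma$ depending only on $n$ and $\delta$. Theorem \ref{t:main} completes the proof.\qed

\end{document}
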